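\documentclass[10pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Oseen}{\mathcal{O}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\IQ}}
\newcommand{\D}{D_K}
\newcommand{\Fam}{\mathscr{F}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\cb}[1]{\sqrt[3]{#1}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[Torsion in class groups of cubic fields]{Beyond the saving $1/\ell$ for the $\ell$-torsion in class groups of cubic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
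Let $\kappa=\log 2/\log 3=0.6309\ldots$. We show, unconditionally and for every positive integer $\ell$, that all but a proportion $O(\sqrt c)$ of the pure cubic fields $K$ satisfy $\#Cl_K[\ell]\leq \D^{1/2-c\ell^{-\kappa}}$. A saving of the same order holds for a positive proportion of the cyclic cubic fields, and on average over the cubic fields with any given quadratic resolvent and friable conductor. The bounds of Ellenberg and Venkatesh, Heath-Brown, and Widmer for these fields save $O(1/\ell)$. The proof uses Hilbert's Theorem 90 to merge relations in the class groups of two fields into a single relation of two thirds of the height.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

This article is concerned with the $\ell$-torsion subgroup $Cl_K[\ell]$ of the class group of a cubic field $K$, and with the way in which the saving over the trivial bound decays as $\ell$ grows. For most pure cubic fields, and for many other cubic fields, we obtain a saving of order $\ell^{-\kappa}$ in place of $\ell^{-1}$, where
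$$\kappa=\frac{\log 2}{\log 3}=0.6309\ldots.$$
All our results are unconditional.

Throughout, $\ell$ is a positive integer, $X\geq 2$, and $\varepsilon>0$ is arbitrary. We write $\D$ for the absolute value of the discriminant of a number field $K$, and $\omega(n)$ for the number of distinct prime factors of $n$. Cubic fields are counted up to isomorphism, and densities refer to the ordering by $\D$.

For $K$ of degree $d$, with class number $h_K$ and regulator $R_K$, Landau's estimate
\begin{equation}\label{Landau}
h_KR_K\ll_{d,\varepsilon}\D^{1/2+\varepsilon}
\end{equation}
gives the trivial bound $\#Cl_K[\ell]\ll_{d,\varepsilon}\D^{1/2+\varepsilon}$. One expects the exponent $\varepsilon$ to be admissible for each fixed $\ell$; see \cite{BS,Duke,Zhang}. We call $\delta$ a \emph{saving} if the exponent $1/2-\delta+\varepsilon$ is admissible. Special arguments are available for $\ell=2$ and $\ell=3$ (see \cite{BSTTTZ,CK,EV}), but our interest is in large $\ell$. Here the basic result is the bound
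\begin{equation}\label{EVbound}
\#Cl_K[\ell]\ll_{d,\ell,\varepsilon}\D^{1/2-1/(2\ell(d-1))+\varepsilon},
\end{equation}
which Ellenberg and Venkatesh \cite{EV} deduced from GRH. The hypothesis serves only to supply small prime ideals of degree one. For the use of the recently announced zero-free half-plane \cite{OAI} in its place we refer to Frei, Sofos, and Widmer \cite{FSW}.

In a pure cubic field $K=\IQ(\cb{ab^2})$, with $a$ and $b$ coprime and squarefree, there is a prime ideal of degree one above each prime $p\equiv2\pmod 3$. Hence (\ref{EVbound}) holds for these fields, with saving $1/(4\ell)$. This is recorded by Heath-Brown \cite[Theorem 1]{HB}, who refers to lectures of Wang. Widmer \cite[Proposition 2]{W2} refined it to
\begin{equation}\label{Wbound}
\#Cl_K[\ell]\ll_{\ell,\varepsilon}\D^{1/2-1/(3\ell)+\varepsilon}b^{1/(3\ell)}.
\end{equation}

More is known if some fields may be discarded. Soundararajan \cite{Sound}, Ellenberg, Pierce, and Wood \cite{EPW}, Frei and Widmer \cite{FW1}, and Pierce, Turnage-Butterbaugh, and Wood \cite{PTW} obtained bounds like (\ref{EVbound}) for almost all members of various families. Heath-Brown and Pierce \cite{HBP} saved $3/(2\ell+2)$ on average over imaginary quadratic fields, for primes $\ell\geq5$. Widmer \cite{W1} went past (\ref{EVbound}) in degrees four and five by showing that few fields have a generator of small height, and this idea was developed in \cite{FW2,KT}. For fixed degree, the saving in each of these works is $O(1/\ell)$. Our first result has a larger order of magnitude.

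\begin{theorem}\label{Thm1}
Let $c>0$. Among all pure cubic fields, those that violate
$$\#Cl_K[\ell]\leq \D^{1/2-c\ell^{-\kappa}}$$
have upper density $O(\sqrt c)$. The implied constant is absolute.
\end{theorem}

The choice $c=\ell^{\kappa-\gamma}$ gives the following statement.

\begin{corollary}\label{Cor1}
Let $\gamma>\kappa$. The pure cubic fields with $\#Cl_K[\ell]\leq\D^{1/2-\ell^{-\gamma}}$ have lower density $1-O(\ell^{-(\gamma-\kappa)/2})$.
\end{corollary}

Theorem \ref{Thm1} comes from a result with a power saving in the number of exceptions. Let $k$ be $\IQ$ or a quadratic field, and let $\Fam_k$ be the set of cubic fields $K$ with $\IQ(\sqrt{\operatorname{disc}K})=k$. Thus $\Fam_\IQ$ consists of the cyclic cubic fields, and $\Fam_{\IQ(\sqrt{-3})}$ of the pure ones. For $K\in\Fam_k$ we have
$$\D=D_kf_K^2,$$
where the \emph{conductor} $f_K$ is a positive integer divisible neither by $27$ nor by the square of a prime other than $3$; see \cite{Hasse}. There are $X^{1/2+o(1)}$ fields in $\Fam_k$ with $\D\leq X$; see \cite{CM}. We say that a positive integer $f$ is \emph{$(c,t)$-factorable} if it has a factorisation into positive integers
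$$f=f_0f_1\cdots f_t\qquad\text{with}\qquad f_j\geq f^{c/2^j}\quad(0\leq j\leq t).$$
Let $t_\ell$ be the least integer with $3^{t_\ell}\geq4\ell$. Then
\begin{equation}\label{tl}
2^{t_\ell}<(12\ell)^\kappa<4.8\,\ell^\kappa.
\end{equation}

\begin{theorem}\label{Thm2}
Let $0<c\leq1$ and $\delta=c/(6\cdot2^{t_\ell})$. Consider the fields $K\in\Fam_k$ with $\D\leq X$ and $(c,t_\ell)$-factorable conductor. With at most $O_{k,\ell,c,\varepsilon}(X^{1/2-\delta+\varepsilon})$ exceptions they satisfy
$$\#Cl_K[\ell]\ll_{k,\ell,c,\varepsilon}\D^{1/2-\delta+\varepsilon}.$$
\end{theorem}

Friable integers are factorable, and so are the conductors of a positive proportion of the cyclic cubic fields. This leads to two further consequences.

\begin{corollary}\label{Cor2}
Let $K$ run over the fields in $\Fam_k$ with $\D\leq X$ for which no prime factor of $f_K$ exceeds $f_K^{1/(3t_\ell)}$. Then
$$\sum_K\#Cl_K[\ell]\ll_{k,\ell}X^{1-\ell^{-\kappa}/90}.$$
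\end{corollary}

\begin{corollary}\label{Cor3}
For every $\ell$, the cyclic cubic fields with $\#Cl_K[\ell]\leq\D^{1/2-\ell^{-\kappa}/120}$ have positive lower density.
\end{corollary}

These results fall well short of the conjecture. The saving still tends to zero, and it exceeds that of (\ref{Wbound}) only for large $\ell$. The method also needs a conductor with many factors, so it says nothing about prime conductors or about cubic fields of squarefree discriminant.

Let us describe the proof. If $Cl_K[\ell]$ is large, the argument of Ellenberg and Venkatesh produces prime ideals $\mathfrak p,\mathfrak p'$ of small norm $p,p'$, and a generator of $(\mathfrak p/\mathfrak p')^\ell$ whose logarithmic height has order $\ell\log pp'$. Ramification forces this height to be $\gg\log\D$, and that comparison is the source of the saving $1/\ell$. As in \cite{HBP,FW2}, we fix $p$ and $p'$ and count the fields that contain such a generator. If there are many, then two of them share most of their ramification. These two become equal over a suitable extension of the base field, and there the quotient of the two generators is a unit at one third of the places above $pp'$. Hilbert's Theorem 90 turns this cancellation into a new element with two thirds of the height, which still satisfies the congruences imposed by the common ramified primes. We repeat the step $t$ times. The height is multiplied by $(2/3)^t$, while the density of the set of fields is raised to the power $2^t$. Balancing these effects gives $3^t\asymp\ell$ and a saving of order $2^{-t}$.

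The repeated use of the Cauchy--Schwarz inequality is the box argument of Erd\H{o}s \cite{Erdos}. Varying the factors of a conductor one at a time is also central to Smith's work \cite{Smith} on $2^\infty$-class groups, and lowering heights by extracting roots is familiar from the Kummer descent in the theory of linear forms in logarithms.

\section{A form of the key lemma}\label{sectionkey}

For a place $v$ of a number field we let $|\cdot|_v$ be the absolute value that extends one of the standard absolute values of $\IQ$, and we let $d_v$ be the local degree over $\IQ$.

Let $Z\geq2$. We say that a cubic field $K$ has a \emph{$Z$-relation} if there are distinct primes $p,p'\leq Z$ not dividing $\D$, prime ideals $\mathfrak p,\mathfrak p'$ of $\Oseen_K$ of norm $p,p'$, and an element $\alpha\in K$ such that
\begin{equation}\label{relation}
\alpha\Oseen_K=(\mathfrak p/\mathfrak p')^\ell\qquad\text{and}\qquad |\alpha|_v\leq e^2|\alpha|_{v'}\quad\text{for all } v,v'\mid\infty.
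\end{equation}
The next proposition is what the proof of \cite[Lemma 2.3]{EV} gives before a height bound is applied; compare \cite[Proposition 2.1]{FW2}. We include the argument because we need the Archimedean condition in (\ref{relation}).

\begin{proposition}[Ellenberg and Venkatesh]\label{keylemma}
Let $K$ be a cubic field without a $Z$-relation. Suppose that $M\geq1$ primes $p\leq Z$ with $p\nmid\D$ are norms of prime ideals of $\Oseen_K$. Then
$$\#Cl_K[\ell]\ll_\varepsilon\D^{1/2+\varepsilon}M^{-1}.$$
\end{proposition}

\begin{proof}
Let $V$ be the quotient of $\prod_{v\mid\infty}\IR$ by the constant vectors, with the norm $\|x\|=\max_{v,v'}(x_v-x_{v'})$ and a Haar measure depending only on the signature of $K$. For $\alpha\in K^\times$ let $\lambda(\alpha)\in V$ be the class of $(\log|\alpha|_v)_v$. Let $I_K$ be the group of fractional ideals, and put
$$P=(I_K\times V)/\{(\alpha\Oseen_K,\lambda(\alpha));\ \alpha\in K^\times\}.$$
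This is an extension of $Cl_K$ by the torus $V/\lambda(\Oseen_K^\times)$, whose volume is $\asymp R_K$. Let $P'\subseteq P$ be the preimage of the group of $\ell$-th powers in $Cl_K$. It has index $\#Cl_K[\ell]$, so by (\ref{Landau}) its volume is $\ll_\varepsilon\D^{1/2+\varepsilon}/\#Cl_K[\ell]$.

Let $B$ be the closed unit ball of $V$. All conjugates of a unit $u$ with $\|\lambda(u)\|\leq2$ have modulus at most $e^2$, so there are $O(1)$ such units. Therefore the image of $\{\mathfrak p^\ell\}\times B$ in $P'$ has volume $\gg1$ for each prime ideal $\mathfrak p$. Choose one $\mathfrak p$ of norm $p$ for each of our $M$ primes. A point common to two of the resulting sets would give a solution of (\ref{relation}). So the sets are disjoint, and $P'$ has volume $\gg M$.
\end{proof}

\section{Lowering heights in Kummer extensions}\label{sectiondescent}

We regard all number fields as subfields of $\Qbar\subset\IC$, and put $\zeta=e^{2\pi i/3}$. The letter $w$ stands for an absolute value on $\Qbar$ that extends a standard absolute value of $\IQ$. For a number field $F$, the group $\Gal(\Qbar/F)$ acts on these by $|x|_{wg}=|gx|_w$, and the orbits correspond to the places of $F$.

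In this section $S$ is a finite set of rational primes containing $3$, and $F$ is a number field that contains $\zeta$ and in which no prime outside $S$ ramifies. For $m\in F^\times$ let $T(m)$ be the set of finite places $v$ of $F$, not above $S$, with $3\nmid\ord_v(m)$. We consider only $m$ with $T(m)\neq\emptyset$. Then $F(\cb m)/F$ is cyclic of degree three, and a finite place not above $S$ ramifies in it if and only if it lies in $T(m)$. Let $\sigma$ be the generator of the Galois group with $\sigma\cb m=\zeta\cb m$. For $\gamma\in F(\cb m)^\times$ we define
$$\Lambda_w(\gamma)=\sum_{j=0}^2\zeta^j\log|\sigma^j\gamma|_w\in\IC.$$
The map $\Lambda_w$ is a homomorphism that vanishes on $F^\times$, and
\begin{equation}\label{sigma}
\Lambda_w(\sigma\gamma)=\zeta^{-1}\Lambda_w(\gamma).
\end{equation}
Consequently, if $g\in\Gal(\Qbar/F)$ and $g\cb m=\zeta^n\cb m$, then
\begin{equation}\label{equiv}
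\Lambda_{wg}(\gamma)=\zeta^{-n}\Lambda_w(\gamma).
\end{equation}
Thus $\Lambda_w(\gamma)^3$ depends only on the place $v$ of $F$ below $w$. We call the function $v\mapsto\Lambda_w(\gamma)^3$ on the finite places of $F$ the \emph{profile} of $\gamma$, and we set
$$s(\gamma)=\sum_{v\nmid\infty}\frac{d_v}{[F:\IQ]}|\Lambda_w(\gamma)|,\qquad a(\gamma)=\max_{w\mid\infty}|\Lambda_w(\gamma)|.$$
If $F$ is replaced by a finite extension unramified outside $S$, then $T(m)$ remains non-empty, and $\Lambda_w(\gamma)$, $s(\gamma)$, and $a(\gamma)$ do not change.

Let $U(F,m)$ be the group of $S$-units of $F(\cb m)$ whose norm to $F$ is $1$. For $\gamma\in U(F,m)$ the three numbers $\log|\sigma^j\gamma|_w$ add up to zero, whence
\begin{equation}\label{realpart}
\log|\gamma|_w=\tfrac23\operatorname{Re}\Lambda_w(\gamma).
\end{equation}
A place $v\in T(m)$ has a single extension to $F(\cb m)$, and $\sigma$ acts trivially on its residue field. So $\gamma^3$ is congruent to $1$ there, and $\gamma$ is congruent to a unique cube root of unity. We denote that root of unity by $r_v(\gamma)$.

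These congruences give a lower bound for the height.

\begin{lemma}\label{Liouville}
Let $\gamma\in U(F,m)$ with $s(\gamma)>0$. Let $q$ be a squarefree positive integer such that all places of $F$ above $q$ lie in $T(m)$. Then
$$\log q\leq3\bigl(s(\gamma)+a(\gamma)+\log2\bigr).$$
\end{lemma}

\begin{proof}
Let $u$ run over the places of $F(\cb m)$, and put $n_u=d_u/[F(\cb m):\IQ]$. By the product formula and (\ref{realpart}),
$$\sum_un_u\log^+|\gamma|_u=\frac12\sum_un_u\bigl|\log|\gamma|_u\bigr|\leq\frac{s(\gamma)+a(\gamma)}3.$$
Since $s(\gamma)>0$ we have $\gamma^3\neq1$. If $u$ lies above a prime $r\mid q$, then its ramification index over $\IQ$ is $3$, so $\log|\gamma^3-1|_u\leq-\frac13\log r$. At every other place $\log|\gamma^3-1|_u$ is at most $3\log^+|\gamma|_u$, plus $\log2$ if $u$ is Archimedean. The product formula for $\gamma^3-1$ now gives $0\leq s(\gamma)+a(\gamma)+\log2-\frac13\log q$.
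\end{proof}

The next lemma is the step that we shall iterate.

\begin{lemma}\label{descent}
Let $m,m'\in F^\times$, where $T(m)\neq\emptyset$, and where $m/m'$ is an $S$-unit but not a cube in $F$. Suppose that $\gamma\in U(F,m)$ and $\gamma'\in U(F,m')$ have the same profile, and that $r_v(\gamma)=r_v(\gamma')$ for all $v\in T(m)=T(m')$. Then there are a field $F''$, unramified outside $S$ and obtained from $F$ by at most two successive cyclic cubic extensions, and an element $\gamma''\in U(F'',m)$ such that
$$s(\gamma'')=\tfrac23s(\gamma),\qquad a(\gamma'')\leq a(\gamma)+a(\gamma').$$
Moreover, $\Lambda_w(\gamma'')\in\{0,1,-\zeta\}\cdot\Lambda_w(\gamma)$ for every non-Archimedean $w$.
\end{lemma}

\begin{proof}
The field $F'=F(\cb{m/m'})$ is cyclic of degree three over $F$ and unramified outside $S$. Put $L=F'(\cb m)=F'(\cb{m'})$. The generator $\sigma$ of $\Gal(L/F')$ multiplies both $\cb m$ and $\cb{m'}$ by $\zeta$, so it restricts to the generators used to define $\Lambda_w(\gamma)$ and $\Lambda_w(\gamma')$. The element $\gamma/\gamma'$ has norm $1$ in $L/F'$. By Hilbert's Theorem 90 there is a $\beta\in L^\times$ with
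$$\gamma/\gamma'=\beta/\sigma\beta.$$
We put
$$\eta=N_{L/F'}(\beta),\qquad F''=F'(\cb\eta),\qquad\gamma''=\beta/\cb\eta.$$

First we check that $F''$ is unramified outside $S$. Let $w$ be non-Archimedean and not above $S$, and let $v'$ be the place of $F'$ below it. As $\gamma/\gamma'$ is an $S$-unit, we have $|\beta|_w=|\sigma\beta|_w=|\sigma^2\beta|_w$, and so
\begin{equation}\label{eta}
|\eta|_w=|\beta|_w^3.
\end{equation}
If $v'$ is unramified in $L$, this shows that $3\mid\ord_{v'}(\eta)$. Otherwise $v'$ lies above a place $v\in T(m)$, and we can write $\beta=(\cb m)^nxy$ with $n\in\IZ$, $x\in F'^\times$, and $|y|_w=1$. Since $\sigma$ acts trivially on the residue field, $\beta/\sigma\beta$ is congruent to $\zeta^{-n}$ at $w$. But $\gamma/\gamma'$ is congruent to $r_v(\gamma)/r_v(\gamma')=1$. Hence $3\mid n$, and
$$\ord_{v'}(\eta)=n\ord_{v'}(m)+3\ord_{v'}(x)$$
is again divisible by $3$. Thus $F''$ is unramified outside $S$. In particular $F''(\cb m)/F''$ has degree three. The norm of $\gamma''$ in this extension is $\eta/\eta=1$, and $\gamma''$ is an $S$-unit by (\ref{eta}). So $\gamma''\in U(F'',m)$.

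By (\ref{sigma}) we have, for all $w$,
\begin{equation}\label{newLambda}
\Lambda_w(\gamma'')=\Lambda_w(\beta)=\frac{\Lambda_w(\gamma)-\Lambda_w(\gamma')}{1-\zeta^{-1}}.
\end{equation}
This gives the bound for $a(\gamma'')$. Now let $v$ be a finite place of $F$. If the common profile vanishes at $v$, then $\Lambda_w(\gamma'')=0$ for all $w\mid v$. If not, then $\Lambda_w(\gamma')=z_w\Lambda_w(\gamma)$ with $z_w^3=1$, and (\ref{equiv}) shows that
$$z_{wg}=z_w\cdot\frac{g\cb{m/m'}}{\cb{m/m'}}\qquad(g\in\Gal(\Qbar/F)).$$
Hence $z_w$ depends only on the place of $F'$ below $w$, and it takes all three possible values as $w$ varies above $v$. It follows that $v$ splits into three places of $F'$, each of local degree $d_v$, on which $z_w$ equals $1$, $\zeta^{-1}$, and $\zeta$. By (\ref{newLambda}) the quotient $\Lambda_w(\beta)/\Lambda_w(\gamma)$ equals $0$, $1$, and $-\zeta$ at these places. Computing $s(\beta)$ over $F'$, we find $s(\gamma'')=s(\beta)=\frac23s(\gamma)$.
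\end{proof}

\section{The main proposition}\label{sectionmain}

We can now bound the number of fields that have a $Z$-relation.

\begin{proposition}\label{mainprop}
For every $k$ and every integer $t\geq1$ there is a constant $C=C(k,t)$ with the following property. Let $Q_0,\ldots,Q_t\geq1$ and $Q=Q_0\cdots Q_t$. Suppose that $2\leq Z\leq Q$ and
\begin{equation}\label{Q0}
Q_0\geq C\,Z^{11\ell(2/3)^t}.
\end{equation}
Let $N$ be the number of fields $K\in\Fam_k$ that have a $Z$-relation and whose conductor has a factorisation $f_K=f_0\cdots f_t$ with $Q_j\leq f_j<2Q_j$ for all $j$. Then
$$N\ll_{k,t,\varepsilon}Q^{1+\varepsilon}Z^2\max_{1\leq j\leq t}Q_j^{-2^{j-t}}.$$
\end{proposition}

We first describe the fields by Kummer theory. Let $E=k(\zeta)$, a field of degree $2$ or $4$. Fix a positive multiple $n_0$ of $3D_k$ such that $\Oseen_E[1/n_0]$ is a principal ideal domain. Fix also a generator $\pi$ for each non-zero prime ideal of this ring, and a finite set of representatives for its units modulo cubes. For squarefree $q$ coprime to $n_0$ put
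$$\W(q)=\Bigl\{\prod_{\pi\mid q}\pi^{e_\pi};\ e_\pi\in\{1,2\}\Bigr\}.$$
These sets are disjoint, and $\#\W(q)\leq16^{\omega(q)}$. We call $q$ the \emph{level} of an element of $\W(q)$.

For $K\in\Fam_k$ the field $KE$ is Galois over $\IQ$ and cyclic of degree three over $E$. Its cubic subfields correspond to the Sylow $2$-subgroups of $\Gal(KE/\IQ)$, so it determines $K$ up to isomorphism. A prime $\pi$ ramifies in $KE/E$ exactly when it divides $f_K$. Given a factorisation $f_K=f_0\cdots f_t$, let $q_j$ be the largest divisor of $f_j$ coprime to $n_0$. The $q_j$ are squarefree and pairwise coprime, and $q_j\geq f_j/(3n_0)$. We can therefore write
\begin{equation}\label{Kummer}
KE=E(\cb{um_0\cdots m_t}),\qquad m_j\in\W(q_j),
\end{equation}
where $u$ is one of the chosen units.

The field $F''$ in Lemma \ref{descent} depends on $\gamma$ and $\gamma'$. The following standard fact shows that there are few possibilities for it.

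\begin{lemma}\label{towers}
Let $S$ be a finite set of primes containing those that divide $n_0$. The number of fields that are unramified outside $S$ and are obtained from $E$ by at most $2t$ successive cyclic cubic extensions is at most $A^{\#S}$, where $A$ depends only on $t$.
\end{lemma}

\begin{proof}
The normal closure over $E$ of such a field is a $3$-extension unramified outside $S$. So the field corresponds to an open subgroup of index at most $9^t$ in the Galois group $G$ of the maximal pro-$3$ extension of $E$ unramified outside $S$. As the ring of $S$-integers of $E$ is principal, the Frattini quotient of $G$ is dual to the group of $S$-units of $E$ modulo cubes. This has dimension at most $4\#S+2$. By Burnside's basis theorem $G$ is topologically generated by that many elements. An open subgroup of index $n$ is the stabiliser of $1$ for a continuous action of $G$ on $\{1,\ldots,n\}$, so there are at most $(n!)^{4\#S+2}$ of them.
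\end{proof}

\begin{proof}[Proof of Proposition \ref{mainprop}]
Implied constants may depend on $k$, $t$, and $\varepsilon$. We assume $N>0$ and $C>3n_0$. Let $\W_j$ be the union of the sets $\W(q)$ with $q<2Q_j$.

For each field counted by $N$ choose a factorisation of the conductor, a representation (\ref{Kummer}), and a $Z$-relation (\ref{relation}). Put $\gamma=\alpha/\sigma\alpha\in KE$. This element has norm $1$ to $E$, and $a(\gamma)\leq6$ by (\ref{relation}). The elements $\sigma^i\alpha$ are the images of $\alpha$ under the three embeddings of $K$. If $w\mid p$, then exactly one of them has absolute value $p^{-\ell}$ and the other two have absolute value $1$. The same holds at $p'$ with $p'^{\,\ell}$ in place of $p^{-\ell}$. Since $\Lambda_w(\gamma)=(1-\zeta^{-1})\Lambda_w(\alpha)$, we obtain $s(\gamma)=\sqrt3\,\ell\log pp'$. We also see that, for non-Archimedean $w$,
\begin{equation}\label{shape}
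\begin{cases}
\Lambda_w(\gamma)=0&\text{if }w\nmid pp',\\
\Lambda_w(\gamma)^3\in\{0,1,-1\}\cdot\bigl((1-\zeta)\ell\log r\bigr)^3&\text{if }w\mid r,\ r\in\{p,p'\}.
\end{cases}
\end{equation}
Over a given field of degree $O(1)$, and for given $p$ and $p'$, only $O(1)$ profiles satisfy (\ref{shape}). So there are $\gg N/Z^2$ fields for which $p$, $p'$, $u$, and the profile of $\gamma$ are the same. We keep these fields, and fix $p$ and $p'$ for the rest of the proof.

For $0\leq j\leq t$, a \emph{system of rank $j$} consists of the following data.
\begin{itemize}
\item[(a)] A set $S_j$ of primes that contains the prime factors of $n_0pp'$ and whose product is at most $n_0Z^2\prod_{i>j}(2Q_i)^2$, together with an $S_j$-unit $u_j\in E$.
\item[(b)] A field $F_j$, unramified outside $S_j$ and obtained from $E$ by at most $2(t-j)$ successive cyclic cubic extensions.
\item[(c)] A non-empty set $\A_j\subseteq\W_0\times\cdots\times\W_j$. For each tuple in $\A_j$ the levels $q_0,\ldots,q_j$ are pairwise coprime, have no prime factor in $S_j$, and satisfy $q_0\geq Q_0/(3n_0)>1$.
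\item[(d)] For each $(m_0,\ldots,m_j)\in\A_j$ an element $\gamma\in U(F_j,u_jm_0\cdots m_j)$, where $S=S_j$. These elements all have the same profile, and they satisfy (\ref{shape}) and
$$s(\gamma)=(2/3)^{t-j}\sqrt3\,\ell\log pp',\qquad a(\gamma)\leq6\cdot2^{t-j}.$$
\end{itemize}
We write $\rho_j=\#\A_j/(Q_0\cdots Q_j)$. The fields that we kept form a system of rank $t$, with $F_t=E$, with $S_t$ the set of prime factors of $n_0pp'$, and with
\begin{equation}\label{start}
\rho_t\gg N/(Z^2Q).
\end{equation}
On the other hand, there is no system of rank $0$ if $C$ is large enough. Indeed, Lemma \ref{Liouville} would give
$$\log\frac{Q_0}{3n_0}\leq6\sqrt3\,(2/3)^t\ell\log Z+18\cdot2^t+3\log2,$$
which contradicts (\ref{Q0}) because $6\sqrt3<11$.

We now try to pass from a system of rank $j\geq1$ to one of rank $j-1$. Call two tuples in $\A_j$ equivalent if they have the same entries $m_0,\ldots,m_{j-1}$ and their elements $\gamma$ have the same values $r_v(\gamma)$ at all places $v$ of $F_j$ above $q_0\cdots q_{j-1}$. Recall that $A^{\omega(n)}\ll_{A,\varepsilon}n^\varepsilon$ for every $A\geq1$. The product in (a) is $\ll Q^4$, and the fields in (b) have degree at most $4\cdot9^t$. Using also Lemma \ref{towers}, we find a number $R$ with $1\leq R\ll Q^{\varepsilon/4}$, independent of $j$ and of the system, such that
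\begin{itemize}
\item[(i)] $\#\W_j\leq RQ_j$;
\item[(ii)] $\A_j$ has at most $B=RQ_0\cdots Q_{j-1}$ equivalence classes;
\item[(iii)] for each set $S_{j-1}$ as in (a), there are at most $R$ pairs consisting of a field $F_{j-1}$ as in (b) and a profile over it that satisfies (\ref{shape}).
\end{itemize}

Suppose that $\rho_j\geq2R/Q_j$, that is, $\#\A_j\geq2B$. By the Cauchy--Schwarz inequality, the number of ordered pairs of distinct equivalent tuples is at least
$$\frac{(\#\A_j)^2}{B}-\#\A_j\geq\frac{(\#\A_j)^2}{2B}.$$
By (i) we can fix $m_j\neq m_j'$ in $\W_j$ that are the last entries of at least $(\#\A_j)^2/(2BR^2Q_j^2)$ of these pairs. Such a pair is determined by its common part $(m_0,\ldots,m_{j-1})$. Let $q_j,q_j'$ be the levels of $m_j,m_j'$. Let $S_{j-1}$ consist of $S_j$ and the prime factors of $q_jq_j'$, and put $u_{j-1}=u_jm_j$. By (c), the levels of each common part have no prime factor in $S_{j-1}$.

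Take one of these pairs, with elements $\gamma$ and $\gamma'$. We apply Lemma \ref{descent} with $S=S_{j-1}$, $F=F_j$, and
$$m=u_jm_0\cdots m_{j-1}m_j,\qquad m'=u_jm_0\cdots m_{j-1}m_j'.$$
The quotient $m/m'=m_j/m_j'$ is an $S_{j-1}$-unit. It has valuation $\pm1$ or $\pm2$ at some $\pi\mid q_jq_j'$. That prime is unramified in $F_j$, so $m/m'$ is not a cube in $F_j$. The set $T(m)$ consists of the places above $q_0\cdots q_{j-1}$. It is non-empty, and $r_v(\gamma)=r_v(\gamma')$ on it because the tuples are equivalent. The profiles agree by (d). The lemma therefore provides a field $F''$ and an element
$$\gamma''\in U(F'',u_{j-1}m_0\cdots m_{j-1}).$$
This element satisfies (\ref{shape}) and the conditions on $s$ and $a$ for rank $j-1$. By (iii), the field $F''$ and the profile of $\gamma''$ are the same for a proportion at least $1/R$ of our pairs. Let $F_{j-1}$ be that field, and let $\A_{j-1}$ be the set of common parts of those pairs. We have obtained a system of rank $j-1$ with
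$$\rho_{j-1}\geq\frac{(\#\A_j)^2}{2BR^3Q_j^2\,Q_0\cdots Q_{j-1}}=\frac{\rho_j^2}{2R^4}.$$

Put $\tau_j=\rho_j/(2R^4)$. We have shown that a system of rank $j\geq1$ with $\tau_j\geq1/Q_j$ gives one of rank $j-1$ with $\tau_{j-1}\geq\tau_j^2$. If $\tau_t^{2^{t-j}}\geq1/Q_j$ held for all $1\leq j\leq t$, we would arrive at a system of rank $0$. Since that is impossible,
$$\rho_t<2R^4\max_{1\leq j\leq t}Q_j^{-2^{j-t}}.$$
Together with (\ref{start}) this proves the proposition.
\end{proof}

\section{Proofs of the theorems}\label{proofs}

\subsection{Small prime ideals of degree one}
For $k=\IQ$ we use Linnik's large sieve argument. For the other families there are no exceptional fields once $Y$ below is large, as in \cite{HB}.

\begin{lemma}\label{primes}
Let $\theta>0$, $Y\geq2$, and $\max\{2,Y^\theta\}\leq Z\leq Y$. For all but $O_{k,\theta,\varepsilon}(Y^\varepsilon)$ fields $K\in\Fam_k$ with $f_K\leq Y$, there are $\gg Z/\log Z$ primes $p\leq Z$ with $p\nmid\D$ that are norms of prime ideals of $\Oseen_K$.
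\end{lemma}

\begin{proof}
We may assume that $Y$ is large in terms of $k$ and $\theta$. Only $O_k(\log Y)$ primes divide $\D$. If $k\neq\IQ$, then a prime $p\nmid\D$ that is inert in $k$ has a transposition as its Frobenius element. It is therefore the norm of a prime ideal of $\Oseen_K$, and the claim follows from the prime number theorem for progressions.

If $k=\IQ$, then $K$ corresponds to a pair $\chi,\overline\chi$ of primitive cubic characters modulo $f_K$. Let $n=\lceil2/\theta\rceil$. The $n$-th power of $\sum_{p\leq Z}\chi(p)$ is a character sum of length $Z^n\geq Y^2$ with coefficients at most $n!$. The large sieve \cite[Theorem 7.13]{IK} gives
$$\sum_{f\leq Y}\ \sideset{}{^*}\sum_{\chi\bmod f}\Bigl|\sum_{p\leq Z}\chi(p)\Bigr|^{2n}\ll_nZ^{2n}.$$
Let $\Pi$ be the number of primes up to $Z$. Then $|\sum_{p\leq Z}\chi(p)|\leq\Pi/4$ for all but $O_n((\log Y)^{2n})$ of our fields. For the remaining ones, the number of primes $p\leq Z$ that split in $K$ is
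$$\frac13\sum_{p\leq Z,\ p\nmid f_K}\bigl(1+2\operatorname{Re}\chi(p)\bigr)\geq\frac\Pi6-\frac{\omega(f_K)}3\gg\frac Z{\log Z}.$$
This proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{Thm2}}
Write $t=t_\ell$. For each field choose a factorisation $f_K=f_0\cdots f_t$ with $f_j\geq f_K^{c/2^j}$, and let $Q_j$ be the power of $2$ with $Q_j\leq f_j<2Q_j$. There are $O_\ell((\log X)^{t+1})$ possible tuples $(Q_0,\ldots,Q_t)$, so it suffices to treat one of them. Its product $Q$ satisfies
$$Q\leq f_K<2^{t+1}Q,\qquad Q\leq X^{1/2},\qquad Q_j\geq\tfrac12Q^{c/2^j}.$$
We may assume that $Q$ is large in terms of $k$, $\ell$, and $c$, since this excludes only finitely many fields. Put $Z=Q^{2\delta}$. As $3^t\geq4\ell$, we have
$$11\ell(2/3)^t\cdot2\delta=\frac{11\ell c}{3^{t+1}}\leq\frac{11c}{12},$$
and hence (\ref{Q0}) holds. Moreover, $Q_j^{-2^{j-t}}\leq2Q^{-c/2^t}=2Q^{-6\delta}$ for $1\leq j\leq t$. By Proposition \ref{mainprop}, the number of our fields that have a $Z$-relation is
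$$\ll_{k,\ell,\varepsilon}Q^{1+\varepsilon+4\delta-6\delta}\leq X^{1/2-\delta+\varepsilon}.$$
We discard them. We also discard the $O_{k,\ell,c,\varepsilon}(X^\varepsilon)$ exceptions in Lemma \ref{primes}, applied with $Y=2^{t+1}Q$ and $\theta=\delta$. For each remaining field, Proposition \ref{keylemma} applies with $M\gg Z/\log Z$. Since $Z\asymp_{k,\ell}\D^\delta$, the theorem follows.

\subsection{Proof of Theorem \ref{Thm1}}
We may assume that $c\leq1/30$. Put $c'=30c$, $t=t_\ell$, and $Y=X^{1/2}$.

The pure cubic fields are the fields $\IQ(\cb{ab^2})$ with $a,b$ positive and $n=ab>1$ squarefree, and the field determines the pair $a,b$ up to order. The conductor is $n$ or $3n$. Each $n$ thus accounts for $2^{\omega(n)-1}$ fields, and there are $\gg Y\log Y$ pure cubic fields with $\D\leq X$ when $X$ is large.

Apply Theorem \ref{Thm2} with $c'$ in place of $c$. By (\ref{tl}) we have $\delta=5c/2^t>c\ell^{-\kappa}$. So the fields with $(c',t)$-factorable conductor satisfy the required inequality, apart from a set of density zero. It remains to count the other fields.

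Put $y_j=Y^{c'/2^j}$, and let $p_0>p_1>\cdots$ be the prime factors of $n$. Suppose that $n$ has at least $j+1$ prime factors greater than $y_j$, for each $0\leq j\leq t$. Then $p_j>y_j\geq f_K^{c'/2^j}$. Taking $f_j=p_j$ for $1\leq j\leq t$ and $f_0=f_K/(p_1\cdots p_t)$, we see that $f_K$ is $(c',t)$-factorable. If $f_K$ is not factorable, there is therefore a $j\leq t$ such that $n$ has at most $j$ prime factors greater than $y_j$.

Let $g_j$ be the multiplicative function, supported on squarefree integers, with $g_j(p)=2$ for $p\leq y_j$ and $g_j(p)=3/2$ for $p>y_j$. For the integers $n$ just described we have $2^{\omega(n)}\leq(4/3)^jg_j(n)$. Once $X$ is so large that $y_t\geq2$, the standard bound for sums of non-negative multiplicative functions \cite[Theorem 01]{HT} and Mertens' theorem give
$$\sum_{n\leq Y}g_j(n)\ll\frac Y{\log Y}\prod_{p\leq Y}\Bigl(1+\frac{g_j(p)}p\Bigr)\ll Y\log Y\Bigl(\frac{\log y_j}{\log Y}\Bigr)^{1/2},$$
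with absolute constants. The number of pure cubic fields with $\D\leq X$ whose conductor is not $(c',t)$-factorable is consequently
$$\ll\sqrt{c'}\,Y\log Y\sum_{j\geq0}\Bigl(\frac4{3\sqrt2}\Bigr)^j\ll\sqrt c\,Y\log Y,$$
because $4<3\sqrt2$. This completes the proof.

\subsection{Proof of Corollary \ref{Cor2}}
Write $t=t_\ell$, and suppose that $f>1$ has no prime factor above $f^{1/(3t)}$. For $j=1,\ldots,t$ in turn, form $f_j$ by multiplying unused prime factors of $f$, taken with multiplicity, until the product first reaches $f^{1/(3\cdot2^j)}$. Each $f_j$ exceeds its target by a factor at most $f^{1/(3t)}$. The product of the primes used thus stays below $f^{2/3}$, so the process can be completed, and the cofactor $f_0$ is at least $f^{1/3}$. Hence $f$ is $(1/3,t)$-factorable.

We apply Theorem \ref{Thm2} with $c=1/3$, and use the trivial bound for the exceptional fields. As there are $O_{k,\varepsilon}(X^{1/2+\varepsilon})$ fields in all, the sum is $\ll_{k,\ell,\varepsilon}X^{1-\delta+2\varepsilon}$. Here $\delta>\ell^{-\kappa}/87$ by (\ref{tl}), and the corollary follows.

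\subsection{Proof of Corollary \ref{Cor3}}
Write $t=t_\ell$. For $c=1/4$ we have $\delta>\ell^{-\kappa}/116$ in Theorem \ref{Thm2}. It is therefore enough to show that the cyclic cubic fields with $(1/4,t)$-factorable conductor have positive lower density.

Let $g(n)=2^{\omega(n)}$ if $n$ is a product of distinct primes congruent to $1$ modulo $3$, and let $g(n)=0$ otherwise. For $f>1$ coprime to $3$ there are $g(f)/2$ cyclic cubic fields of conductor $f$. Both $\sum_{n\leq Y}g(n)$ and the number of all cyclic cubic fields of conductor at most $Y$ are asymptotic to positive multiples of $Y$; see \cite{Cohn}.

Let $Y$ be large. For $1\leq j\leq t$ choose a prime $p_j\equiv1\pmod3$ with $Y^{1/2^{j+2}}<p_j\leq Y^{1/2^{j+1}}$. These ranges are disjoint, and $P=p_1\cdots p_t\leq Y^{1/2}$. If $Y/(2P)<f_0\leq Y/P$, then $f=f_0P$ is at most $Y$ and is $(1/4,t)$-factorable. The sum of $g(f_0)$ over such $f_0$ coprime to $P$ is $\gg Y/P$, because the multiples of $p_j$ contribute only $O(Y/(Pp_j))$. By Mertens' theorem for progressions, the sum of $1/P$ over all choices of the primes is $\gg_t1$. Finally, an integer $f\leq Y$ has fewer than $2^{t+2}$ prime factors above $Y^{1/2^{t+2}}$, so it arises $O_t(1)$ times. We have thus found $\gg_tY$ fields, as required.

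\begin{thebibliography}{99}

\bibitem{BSTTTZ}
M.~Bhargava, A.~Shankar, T.~Taniguchi, F.~Thorne, J.~Tsimerman, and Y.~Zhao, \emph{Bounds on $2$-torsion in class groups of number fields and integral points on elliptic curves}, J. Amer. Math. Soc. \textbf{33} (2020), 1087--1099.

\bibitem{BS}
A.~Brumer and J.~H. Silverman, \emph{The number of elliptic curves over $\mathbb Q$ with conductor $N$}, Manuscripta Math. \textbf{91} (1996), 95--102.

\bibitem{CK}
S.~Chan and P.~Koymans, \emph{A new pointwise bound for $3$-torsion of class groups}, preprint (2025).

\bibitem{CM}
H.~Cohen and A.~Morra, \emph{Counting cubic extensions with given quadratic resolvent}, J. Algebra \textbf{325} (2011), 461--478.

\bibitem{Cohn}
H.~Cohn, \emph{The density of abelian cubic fields}, Proc. Amer. Math. Soc. \textbf{5} (1954), 476--477.

\bibitem{Duke}
W.~Duke, \emph{Bounds for arithmetic multiplicities}, Proceedings of the International Congress of Mathematicians (Berlin, 1998), Vol.~II, 163--172.

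\bibitem{EPW}
J.~Ellenberg, L.~B. Pierce, and M.~M. Wood, \emph{On $\ell$-torsion in class groups of number fields}, Algebra Number Theory \textbf{11} (2017), 1739--1778.

\bibitem{EV}
J.~Ellenberg and A.~Venkatesh, \emph{Reflection principles and bounds for class group torsion}, Int. Math. Res. Not. (2007), Art. ID rnm002.

\bibitem{Erdos}
P.~Erd\H{o}s, \emph{On extremal problems of graphs and generalized graphs}, Israel J. Math. \textbf{2} (1964), 183--190.

\bibitem{FSW}
C.~Frei, E.~Sofos, and M.~Widmer, \emph{Some applications of the quasi-Riemann hypothesis to class groups and small generators of number fields}, arXiv:2610.18491.

\bibitem{FW1}
C.~Frei and M.~Widmer, \emph{Average bounds for the $\ell$-torsion in class groups of cyclic extensions}, Res. Number Theory \textbf{4} (2018), Paper No.~34.

\bibitem{FW2}
C.~Frei and M.~Widmer, \emph{Averages and higher moments for the $\ell$-torsion in class groups}, Math. Ann. \textbf{379} (2021), 1205--1229.

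\bibitem{HT}
R.~R. Hall and G.~Tenenbaum, \emph{Divisors}, Cambridge Tracts in Mathematics, vol.~90, Cambridge University Press, 1988.

\bibitem{Hasse}
H.~Hasse, \emph{Arithmetische Theorie der kubischen Zahlk\"orper auf klassenk\"orpertheoretischer Grundlage}, Math. Z. \textbf{31} (1930), 565--582.

\bibitem{HB}
D.~R. Heath-Brown, \emph{$\ell$-torsion in class groups via Dirichlet $L$-functions}, arXiv:2412.07701.

\bibitem{HBP}
D.~R. Heath-Brown and L.~B. Pierce, \emph{Averages and moments associated to class numbers of imaginary quadratic fields}, Compos. Math. \textbf{153} (2017), 2287--2309.

\bibitem{IK}
H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloquium Publications, vol.~53, 2004.

\bibitem{KT}
P.~Koymans and J.~Thorner, \emph{Bounds for moments of $\ell$-torsion in class groups}, Math. Ann. \textbf{390} (2024), 3221--3237.

\bibitem{OAI}
OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint (2026), github.com/openai/math.

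\bibitem{PTW}
L.~B. Pierce, C.~L. Turnage-Butterbaugh, and M.~M. Wood, \emph{An effective Chebotarev density theorem for families of number fields, with an application to $\ell$-torsion in class groups}, Invent. Math. \textbf{219} (2020), 701--778.

\bibitem{Smith}
A.~Smith, \emph{$2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture}, arXiv:1702.02325.

\bibitem{Sound}
K.~Soundararajan, \emph{Divisibility of class numbers of imaginary quadratic fields}, J. London Math. Soc. (2) \textbf{61} (2000), 681--690.

\bibitem{W1}
M.~Widmer, \emph{Bounds for the $\ell$-torsion in class groups}, Bull. London Math. Soc. \textbf{50} (2018), 124--131.

\bibitem{W2}
M.~Widmer, \emph{A short remark on the $\ell$-torsion part of class groups}, arXiv:2603.08121.

\bibitem{Zhang}
S.-W. Zhang, \emph{Equidistribution of CM-points on quaternion Shimura varieties}, Int. Math. Res. Not. (2005), 3657--3689.

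\end{thebibliography}

\end{document}
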